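\documentclass[12pt]{amsart}
\usepackage[margin=75pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\N{\mathbb{N}}
\def\E{\mathbb{E}}\def\Pr{\mathbb{P}}
\def\eps{\varepsilon}\def\les{\lessapprox}\def\ges{\gtrapprox}
\def\bc{\mathbf{c}}\def\bB{\mathbf{B}}\def\bU{\mathbf{U}}\def\bC{\mathbf{C}}
\def\one{\mathbf{1}}

\begin{document}
\title{Prime number theorem for systems of linear complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a prime number theorem for dynamical systems of linear complexity. If a bounded sequence has at most $n^{1+o(1)}$ distinct subwords of length $n$, then its average over the primes is approximated by its average over the integers without small prime factors. Consequently, ergodic averages along primes converge at every point of every primitive substitution subshift, and every orbit of every totally uniquely ergodic interval exchange transformation is equidistributed at prime times. No Diophantine condition, rigidity or rate of mixing is assumed.
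\end{abstract}
\maketitle

\section*{Introduction}

Let $T$ be a map of a compact metric space $\Omega$. One says that \emph{a prime number theorem holds} for $(\Omega,T)$ if the averages
\begin{equation}\label{eq:avg}
\frac1N\sum_{p\le N}F(T^px)\log p
\end{equation}
converge for every continuous $F$ and \emph{every} $x\in\Omega$. Convergence for almost every $x$ is a theorem of Bourgain \cite{Bo1} and Wierdl \cite{Wi}. Convergence everywhere has been obtained one family at a time:
\begin{itemize}
\item rotations and nilsystems (Vinogradov, Green--Tao \cite{GT2}),
\item the sum of digits, the Rudin--Shapiro sequence and primitive automata (Mauduit--Rivat \cite{MR1,MR2}, M\"ullner \cite{Mu}),
\item the Zeckendorf sum of digits (Drmota--M\"ullner--Spiegelhofer \cite{DMS}) and certain Pisot substitutions that code toral rotations (Chang--Verwee \cite{CV}),
\item special rank one systems and interval exchanges (Bourgain \cite{Bo2}, Ferenczi--Mauduit \cite{FM}),
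\item some regular Toeplitz subshifts (Fr\k{a}czek--Kanigowski--Lema\'nczyk \cite{FKL}),
\item uniquely ergodic analytic skew products (Kanigowski--Lema\'nczyk--Radziwi\l\l\ \cite{KLR}).
\end{itemize}
Each of these proofs uses a special feature of the system: a group law, a numeration system, or very good periodic approximations. The authors of \cite{KLR} point out the lack of a general criterion. Zero entropy and unique ergodicity together are not enough \cite{FKL,KLR}. For substitutions of non-constant length the problem is raised in \cite{DMS}.

We give a criterion which involves only the number of orbit segments. For a sequence $f$ let $P_f(n)$ be the number of distinct words $(f(k+1),\dots,f(k+n))$.

\begin{theorem}\label{thm:main}
Let $\Phi(n)=n^{1+o(1)}$, and let $\mathcal F_\Phi$ be the set of $f:\N\to\C$ with $|f|\le1$ and $P_f\le\Phi$. Let $w\ge2$ and $W=\prod_{p\le w}p$. Then
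\[
\limsup_{N\to\infty}\ \sup_{f\in\mathcal F_\Phi}\Big|\frac1N\sum_{p\le N}f(p)\log p-\frac{W}{\varphi(W)}\cdot\frac1N\sum_{\substack{n\le N\\(n,W)=1}}f(n)\Big|\ll_\Phi w^{-1/200}.
\]
\end{theorem}

Thus for such sequences the only obstructions to a prime number theorem are visible in arithmetic progressions of fixed modulus. Call a map \emph{totally uniquely ergodic} if all its positive powers are uniquely ergodic. This is the case for any uniquely ergodic map that is weakly mixing, or merely totally ergodic.

\begin{corollary}\label{cor:subshift}
Let $(\Omega,T)$ be a totally uniquely ergodic subshift with at most $n^{1+o(1)}$ words of length $n$. For every continuous $F$ the averages \eqref{eq:avg} converge, uniformly in $x$, to the integral of $F$ against the invariant measure.
\end{corollary}

\begin{corollary}\label{cor:subst}
A prime number theorem holds for the subshift of every primitive substitution.
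\end{corollary}

\begin{corollary}\label{cor:iet}
Let $T$ be a totally uniquely ergodic interval exchange transformation of $[0,1)$. For every $x$ the sequence $\{T^px\}$ is equidistributed as $p$ runs over the primes.
\end{corollary}

In Corollary \ref{cor:subst} nothing is assumed about the length of the substitution or the eigenvalues of its matrix. Corollary \ref{cor:iet} holds for any permutation and any lengths, however well approximable. It covers, for instance, all totally uniquely ergodic extensions of rotations by step functions with values in a finite group.

Let us comment on the method. For M\"obius disjointness it is enough to compare $f(m_1n)$ with $f(m_2n)$ for fixed $m_1,m_2$, and with logarithmic averaging the ergodic systems of linear complexity were treated by Frantzikinakis and Host \cite{FH}. To reach the primes, the sieve of Duke--Friedlander--Iwaniec \cite{DFI} and Harman \cite{Ha} asks for type I sums up to $X^{1/2-\eps}$ and type II sums up to $X^{1/3-\eps}$. We obtain both, with a power saving, after removing from $f$ its major arcs. The main new ingredient is Proposition \ref{prop:smooth}. It says that whatever the dilates $f(m\,\cdot)$ have in common survives averaging over a large set of return times. Its proof uses an extremal argument in the spirit of the flattening of Bourgain--Gamburd \cite{BG} and of Tao's entropy decrement \cite{Ta}.

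We end with three remarks on the scope of the result.
\begin{enumerate}
\item The proof gives no rate of convergence, whereas \cite{MR1,MR2,DMS} obtain power savings in their cases.
\item The theorem concerns finitely valued sequences. It does not contain the main result of \cite{KLR}.
\item The statement of Theorem \ref{thm:main} for $\Phi(n)=Cn^{1/\theta}$ would imply the prime number theorem in almost all intervals of length $N^\theta$: take $f$ constant on such intervals, with suitable signs. To our knowledge this is open for small $\theta$.
\end{enumerate}

\section{Outline of the proof}

Let $f$ be supported on $(X/2,X]$. Suppose that $f(mn)$ correlates with $a_mb_n$ for $m\sim M$, where $M\le X^{1/3-\eps}$.

\subsection{Folding}
All words of length $L$ occur in $X^{o(1)}$ places of length $L$. So a function of the word around $y$ depends only on a \emph{state} of $y$, which takes about $L$ values. By the divisor bound, the multiples of a typical $m$ are spread over nearly all states. This already gives the type I estimate.

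\subsection{Smoothing}
The correlation implies that the short vectors $(f(mn+mh))_h$, for different $m$, point in correlated directions. We replace each vector by the associated positive semi-definite matrix, so that all inner products are non-negative. We then describe the common part of these matrices along long intervals of $n$, using a code with as few codewords as possible.

Now shift $mn$ by a return time $k$. The matrices do not change on a certain union of intervals, so the old and new codewords agree there. In the variable $n$ this set is dilated by $1/m$, and its dilates for different $m$ are almost independent. If the codewords agreed only on this set, the new codeword would reveal much about $m$. By minimality of the code it cannot. Hence the codeword is essentially unchanged by the shift. Working upwards through the scales, we find that the correlation survives convolution with a measure $\nu$ spread over about $X/M$ integers.

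\subsection{From smoothing to characters}
The measure $\nu$ has only about $M$ large Fourier coefficients. Since $M^3<X$, the geometry of numbers forces the relevant frequencies to be rationals with a common denominator. This yields a Dirichlet character correlating with $f$ on an interval of length $M$. Low complexity rules out large conductors, and small conductors belong to the major arcs.

\subsection{The sieve}
The type I and II estimates detect the primes together with a few products of two or three primes. As in \cite{HB} and \cite{KLR}, we bound the contribution of these products from above. The major arcs are evaluated by Gallagher's prime number theorem.

\subsection*{Plan of the paper}
Part 1 concerns sequences of linear complexity and does not involve primes. Section \ref{sec:basic} contains three basic lemmas, Section \ref{sec:char} treats sums twisted by characters, and Section \ref{sec:smooth} proves the smoothing result. In Part 2 we estimate type I sums in Section \ref{sec:typeI} and type II sums in Sections \ref{sec:inverse} and \ref{sec:typeII}. Theorem \ref{thm:main} and its corollaries are deduced in Section \ref{sec:proof}.

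\subsection*{Notation}
We write $e(\alpha)=e^{2\pi i\alpha}$, $\|\alpha\|$ for the distance to the nearest integer, and $c_r(n)=\sum^*_{c\bmod r}e(cn/r)$ for the Ramanujan sum. A star restricts a sum to reduced residues or to primitive characters. The notation $m\sim M$ means $M<m\le2M$. The symbols $\E$ and $\Pr$ denote averages and probabilities, and $\E_{h\le H}$ runs over $1\le h\le H$. Implied constants may depend on $\Phi$.

The type I and II estimates are proved by contradiction. So in Sections \ref{sec:basic} and \ref{sec:smooth}--\ref{sec:typeII} we work with a sequence of values $X\to\infty$, and all objects may depend on $X$ unless they are called \emph{fixed}. We take limits along a non-principal ultrafilter on this sequence. We write $A\les B$ for $|A|\le X^{o(1)}B$, and $A\approx B$ if $A\les B\les A$. Thus either $|A|\ges1$, or $|A|\le X^{-\eta}$ for some fixed $\eta>0$. We often use the \emph{diagonal argument}: if for every fixed $\delta>0$ an object exists satisfying certain bounds with loss $X^\delta$, then one exists satisfying them with loss $X^{o(1)}$.

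\part{Sequences of linear complexity}

\section{Properties of sequences of linear complexity}\label{sec:basic}

From now on, except in Section \ref{sec:char}, $f:\Z\to\C$ vanishes outside $(X/2,X]$ and satisfies $|f|\le1$ and $P_f\le\Phi$. Given an integer $M\le X^{1/2}$ we put $N=X/M$. We write $\E_m$ for the average over $m\sim M$ and $\E_x$ for the average over $|x|\le10N$.

An \emph{$L$-block} is an interval $[aL,(a+1)L)$ with $a\in\Z$. A set is \emph{$L$-small} if it is covered by $\les1$ intervals of length $L$. A function on $\Z$ is \emph{$L$-local} if its value at $y$ depends only on the word $(f(y+t))_{|t|\le L}$.

The first lemma is a form of the known fact that linear complexity implies finite rank \cite{Fe}.

\begin{lemma}\label{lem:fold}
For every integer $1\le L\le X$ there is a map $\pi_L:\Z\to\Z$, with $L$-small image, which is a translation on each $L$-block and satisfies $f(\pi_L(y)+t)=f(y+t)$ for all $y$ and $|t|\le10L$.
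\end{lemma}

\begin{proof}
Put $K=21L$. Every word of length $K$ occurs at a position $\ge-K$, and we count first occurrences from $-K$. Suppose $j\ge0$ is the first occurrence of a word of length $K$. Then each of $j-K,\dots,j$ is the first occurrence of a word of length $2K$, because that word contains the former one. So a $2K$-separated set of first occurrences of words of length $K$ has at most $1+P_f(2K)/K\les1$ elements. Translate each $L$-block, with its $10L$-neighbourhood, to the first occurrence of the word it carries.
\end{proof}

\begin{lemma}\label{lem:collide}
Let $M\le L\le X$ and let $\sigma$ be a probability measure on $\Z$. Let $\Pi_m$ be the law of $\pi_L(mx)+s$, where $x$ is uniform in $|x|\le10N$ and $s$ is independent of $x$ with law $\sigma$. Then
\[
\E_m\|\Pi_m\|_2^2\les\frac1L+\frac{\|\sigma\|_2^2}N.
\]
\end{lemma}

\begin{proof}
We count solutions of $\pi_L(mx)+s=\pi_L(mx')+s'$. Those with $x=x'$ have $s=s'$ and give the second term. For the others, fix $s,s'$ and the two $L$-blocks containing $mx$ and $mx'$; there are $\ll(X/L)^2$ pairs of blocks. The equation then prescribes the non-zero integer $m(x'-x)\ll X$. This leaves $\les1$ choices for $m$ and $\ll L/M$ choices for $(x,x')$. The total is $\les(X/L)^2(L/M)/(MN^2)=1/L$.
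\end{proof}

The next lemma says that different dilates of a slowly varying, repetitive function are almost orthogonal, whatever their offsets.

\begin{lemma}\label{lem:dilate}
Let $Z=X^{\zeta+o(1)}$ be an integer, with $\zeta>0$ fixed and $Z^{100}\le M$. Let $L_1\ge M/Z$ be an integer, and put
\[
L'=L_1Z^{50},\qquad L=L_1Z^{60},\qquad H=\lfloor L/M\rfloor.
\]
Assume $L\le X$. Let $\phi:\Z\to\C$ satisfy, for all $y$ and all intervals $I$,
\[
\phi(y)\ll1,\qquad \phi(y+1)-\phi(y)\ll1/L_1,\qquad \sum_{y\in I}\phi(y)\ll L_1Z.
\]
Let $\tilde\phi(y)=\epsilon(y)\phi(\pi_{L'}y)$, where $|\epsilon|=1$ and $\epsilon$ is constant on $L'$-blocks. If the integers $v_m$ lie in an $L$-small set and $|a_m|\le1$, then
\[
\E_{h\le H}\big|\E_m a_m\tilde\phi(v_m+mh)\big|^2\les1/Z.
\]
\end{lemma}

\begin{proof}
Put $H'=\lfloor L'/(MZ)\rfloor$ and
\[
\Gamma_{m,m'}(y,y')=\big|\E_{j\le H'}\phi(y+mj)\overline{\phi(y'+m'j)}\big|.
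\]
Expand the square, fix $m,m'$, and write $y_h=\pi_{L'}(v_m+mh)$ and $y'_h=\pi_{L'}(v_{m'}+m'h)$. For all but a proportion $O(1/Z)$ of the $h$, the points $v_m+m(h+j)$ with $0\le j\le H'$ lie in one $L'$-block, and likewise for $m'$. Moving $y$ and $y'$ by at most $L_1/Z$ changes $\Gamma_{m,m'}$ by $O(1/Z)$. Hence the term $(m,m')$ is at most
\[
\int\Gamma_{m,m'}\,d\lambda_{m,m'}+O(1/Z),
\]
where $\lambda_{m,m'}$ is the law of $(y_h+u,y'_h+u')$ with $h\le H$ and $0\le u,u'\le L_1/Z$ uniform and independent. These laws live on $S\times S$ for one $L'$-small set $S$.

We claim that $\lambda_{m,m'}\ll Z^3/(LL_1)$ pointwise for most pairs. All points $v_m+mh$ lie in $\les Z^{10}$ $L'$-blocks. So the differences of the translations by which $\pi_{L'}$ acts on these blocks form a set $\mathcal D$ of size $\les Z^{20}$. If $h$ and $\tilde h$ contribute to the same point, then
\[
m(h-\tilde h)=d+O(L_1),\qquad m'(h-\tilde h)=d'+O(L_1)
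\]
for some $d,d'\in\mathcal D$. If also $|h-\tilde h|\ge L'/M$, then $m'/m=d'/d+O(Z^{-50})$. The proportion of pairs $(m,m')$ for which this can happen is $\les Z^{40}(Z^{-50}+1/M)\ll Z^{-10}$, and we discard them. For the other pairs, the $h$ contributing to a given point lie in an interval of length $L'/M$. On it $v_m+mh$ visits $O(1)$ blocks, each accounting for $\ll1+L_1/(ZM)\ll ZL_1/M$ such $h$. Dividing by $H(L_1/Z)^2$ gives the claim.

Let $\phi_0$ be the restriction of $\phi$ to a union of $\les1$ intervals of length $O(L')$ containing the $L'$-neighbourhood of $S$. Put $A(t)=\sum_y\phi_0(y+t)\overline{\phi_0(y)}$. Then
\[
\E_{m,m'}\sum_{y,y'\in S}\Gamma_{m,m'}(y,y')^2\le\E_{j,j'\le H'}\big|\E_mA(m(j-j'))\big|^2.
\]
For $d\ne0$, comparing a sum over a progression with a sum over an interval gives
\[
\E_m\phi_0(y+md)\les\frac{L_1Z}{M|d|}+\frac{|d|}{L_1}.
\]
We use this for $|j-j'|>L_1Z/M$ and the trivial bound otherwise. The previous right-hand side is therefore
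\[
\les L'^2\Big(\frac{L_1Z}{MH'}+\frac{H'^2}{L_1^2}\Big)\ll L'^2Z^{-48}.
\]
So the remaining pairs contribute $\les Z^3L'^2Z^{-48}/(LL_1)=Z^{-5}$ to $\E_{m,m'}\int\Gamma_{m,m'}^2\,d\lambda_{m,m'}$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Sums twisted by characters and Ramanujan sums}\label{sec:char}

We use the following bound of Burgess \cite{Bu}, valid for every modulus. If $\chi$ is primitive modulo $q$ and $t_1,\dots,t_4\in[1,T]$ take at least three distinct values, then for every $\delta>0$,
\begin{equation}\label{eq:burgess}
\sum_{y\bmod q}\chi(y+t_1)\chi(y+t_2)\overline\chi(y+t_3)\overline\chi(y+t_4)\ll_\delta q^{1/2+\delta}T^3.
\end{equation}

\begin{lemma}\label{lem:char}
Let $f:\Z\to\C$ satisfy $|f|\le1$ and $P_f(n)\le Bn^{3/2}$ for all $n$. Let $\chi$ be primitive modulo $q\ge1$, let $\mathcal D\subset[D,2D)$ consist of integers coprime to $q$, and put
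\[
g(y)=\chi(y)\sum_{d\in\mathcal D}\frac{\mu(d)}{\varphi(d)}c_d(y).
\]
Let $I$ be an interval with $|I|\ge(qD)^{10}$; if $D=1$ it suffices that $|I|\ge q$. Then
\[
\sum_{y\in I}f(y)g(y)\ll B^{1/4}|I|(qD)^{-1/200}.
\]
\end{lemma}

\begin{proof}
Put $T=\lceil(qD)^{1/16}\rceil$. We average over the shifts $y\mapsto y+t$, $t\le T$, at a cost $O(TD)$. We then use H\"older's inequality and bound the maximum over the words of length $T$ by their sum. Up to that error, the left-hand side is at most
\begin{equation}\label{eq:fourth}
|I|\Big(BT^{3/2}\,\E_{t_1,\dots,t_4\le T}\big|\E_y\,g(y+t_1)g(y+t_2)\overline{g(y+t_3)g(y+t_4)}\big|\Big)^{1/4},
\end{equation}
where $y$ runs over $I$. We may replace the average over $y$ by the average over a full period. If $|I|\ge(qD)^{10}$ the error is $O(qD^8/|I|)$. If $D=1$ we enlarge $I$ to a union of periods before expanding the fourth power.

By the Chinese remainder theorem, the complete average is the product of the average in \eqref{eq:burgess} and a sum $S(\mathbf t)$ over squarefree $d_1,\dots,d_4\in\mathcal D$ of products of local factors. The function $c_p(y+t)/(p-1)$ equals $1$ if $p\mid y+t$, and $-1/(p-1)$ otherwise. So the local factor at a prime dividing $d_1\cdots d_4$ is $O(1/p)$, and $S(\mathbf t)\ll(\log2D)^{O(1)}$ for all $\mathbf t$.

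Suppose the $t_i$ take at least three values. Then one of them, say $t_1$, differs from all the others; put $A=\prod_{i>1}|t_1-t_i|\le T^3$. If $p\mid d_1$ and $p\nmid A$, the local factor vanishes when $p\nmid d_2d_3d_4$ and is $O(p^{-2})$ otherwise. Hence for every $\delta>0$,
\[
S(\mathbf t)\ll_\delta D^\delta\sum_{d_1\in\mathcal D}\frac{(d_1,A)}{d_1^2}\ll D^{-1+\delta}T^3.
\]
The remaining $\mathbf t$ have proportion $O(T^{-2})$. So the bracket in \eqref{eq:fourth} is
\[
\ll_\delta B(qD)^\delta T^{3/2}\big(T^{-2}+T^6(qD)^{-1/2}\big)\ll B(qD)^{-1/32+\delta}.\qedhere
\]
\end{proof}

\section{Smoothing by return times}\label{sec:smooth}

Let $\mathcal C$ be the cone of positive semi-definite $H_0\times H_0$ matrices, with inner product $\langle A,A'\rangle=\E_{h,h'\le H_0}A_{hh'}\overline{A'_{hh'}}$. The size $H_0$ plays no role here. What matters is that $\langle A,A'\rangle\ge0$ on $\mathcal C$.

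Given functions $U_m:\Z\to\mathcal C$ for $m\sim M$, and a probability measure $\sigma$ on $\Z$, put
\[
B_\sigma(x)=\E_m\E_{s\sim\sigma}U_m(mx+s),\qquad \mathcal E(\sigma)=\E_x\|B_\sigma(x)\|^2.
\]

\begin{proposition}\label{prop:smooth}
Let $\eps>0$ be fixed, $X^\eps\le M\le X^{1/3}$ and $M\le L_0\le X^{1/2}$. Suppose the $U_m$ are $L_0$-local, vanish outside $[-2X,3X]$ and satisfy $\|U_m(y)\|\le1$. If $\mathcal E(\delta_0)\ges1$, then there is a probability measure $\nu$ on $[-X,X]$ such that $\mathcal E(\nu*\nu)\ges1$ and $\nu(I)\les L_0/X$ for every interval $I$ of length $L_0$.
\end{proposition}

\begin{proof}
Call a fixed $t\le1$ \emph{admissible} if there are an integer $L_1=X^{t+o(1)}$ in $[L_0,X]$ and a probability measure $\nu$ on $[-L_1,L_1]$ with
\[
\mathcal E(\nu*\nu)\ges1,\qquad \nu(I)\les L_0/L_1\quad\text{whenever }|I|=L_0.
\]
The exponent of $L_0$ is admissible, with $\nu=\delta_0$. By the diagonal argument there is a largest admissible $t$, and we must show that $t=1$.

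Suppose $t<1$, take corresponding $L_1$ and $\nu$, and put $\sigma=\nu*\nu$. Fix $\zeta>0$ so small that $Z=\lfloor X^\zeta\rfloor$ satisfies
\[
Z^{100}\le M,\qquad L_1Z^{60}\le X,\qquad L_0Z^{60}\le N.
\]
Define $L',L,H$ as in Lemma \ref{lem:dilate}. We will show that some $t+z>t$ is admissible.

\medskip\noindent\textbf{Step 1. A minimal code.}
Give $\mathcal C^H$ the inner product $\langle\bc,\bc'\rangle=\E_{h\le H}\langle\bc(h),\bc'(h)\rangle$. Put
\[
\bB(x)=(B_\sigma(x+h))_{h\le H},\qquad \bU_m(v)=(U_m(v+mh))_{h\le H}.
\]
Then $\E_x\|\bB(x)\|^2=\mathcal E(\sigma)\ges1$. By locality,
\begin{equation}\label{eq:BU}
\bB(x)=\E_m\E_{s\sim\sigma}\bU_m(\pi_L(mx)+s).
\end{equation}
A \emph{labelling} is a function $\ell$ on $\{|x|\le10N\}$. Its \emph{codewords} are the conditional means $\bc_\lambda=\E(\bB(x)\mid\ell(x)=\lambda)\in\mathcal C^H$, and its \emph{energy} is $\E_x\|\bc_{\ell(x)}\|^2$. Let $\rho\ge0$ be the infimum of the exponents for which some labelling has $\les X^\rho$ labels and energy $\ges1$. By the diagonal argument it is attained. Take such a labelling $\ell$, and write $\Pr(\lambda)=\Pr(\ell(x)=\lambda)$.

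Let $\omega>0$ be fixed. By minimality there is a fixed $\eta=\eta(\omega)>0$ such that every labelling with at most $X^{\rho-\omega}$ labels has energy at most $X^{-4\eta}$. Call $\lambda,\lambda'$ \emph{$\omega$-neighbours} if $\langle\bc_\lambda,\bc_{\lambda'}\rangle\ge X^{-\eta}$. Call $\lambda$ \emph{$\omega$-crowded} if it has more than $X^{2\omega}$ such neighbours. We claim that
\begin{equation}\label{eq:crowded}
\Pr(\ell(x)\text{ is $\omega$-crowded})\le X^{-\eta(\omega)}.
\end{equation}
We may assume that crowded labels exist. Select each label independently with probability $X^{-3\omega/2}$. With positive probability at most $X^{\rho-\omega}$ labels are selected and every crowded label has a selected neighbour. Replace each crowded label by such a neighbour, and each other label by any selected label. The new labelling $\ell'$ is a function of $\ell$, so
\[
X^{-\eta}\,\Pr(\ell(x)\text{ is crowded})\le\E_x\langle\bc_{\ell(x)},\bc_{\ell'(x)}\rangle=\E_x\langle\bB(x),\bc_{\ell'(x)}\rangle.
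\]
The right-hand side is at most the square root of the energy of $\ell'$, hence at most $X^{-2\eta}$. This proves \eqref{eq:crowded}.

We now fix
\[
\omega_0=\zeta/10,\qquad 0<z<\min(\zeta/10,\eta(\omega_0)/2),
\]
and put $Z_1=\lfloor X^z\rfloor$ and $L_*=L_1Z_1$. Note that $\ell$ and $\eta(\cdot)$ do not depend on $z$.

\medskip\noindent\textbf{Step 2. States.}
Let $\Pi_m$ be the law of $\pi_L(mx)+s$ with $s\sim\sigma$. These laws are supported on one $L$-small set $\mathcal V$. Since $\|\sigma\|_2^2\les L_0/L_1\le N/L$, Lemma \ref{lem:collide} gives $\E_m\|\Pi_m\|_2^2\les1/L$. By \eqref{eq:BU}, the mean of $\langle\bc_{\ell(x)},\bU_m(\pi_L(mx)+s)\rangle$ is the energy of $\ell$.

For $\delta>0$ put $A_m(\lambda,v)=\Pr(\ell(x)=\lambda,\ \pi_L(mx)+s=v)$ if
\[
\langle\bc_\lambda,\bU_m(v)\rangle\ge\delta\quad\text{and}\quad\Pi_m(v)\le1/(\delta L),
\]
and $A_m(\lambda,v)=0$ otherwise. By Markov's inequality we can choose $\delta=X^{-o(1)}$ with $\E_m\sum_{\lambda,v}A_m(\lambda,v)\ges1$. Moreover,
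\begin{equation}\label{eq:A}
\sum_vA_m(\lambda,v)\le\Pr(\lambda),\qquad L\sum_\lambda A_m(\lambda,v)\les1,\qquad LA_m(\lambda,v)\les\langle\bc_\lambda,\bU_m(v)\rangle.
\end{equation}
With $\bC_m(v)=L\sum_\lambda A_m(\lambda,v)\bc_\lambda$ we have
\begin{equation}\label{eq:CU}
\E_m\frac1L\sum_{v\in\mathcal V}\langle\bC_m(v),\bU_m(v)\rangle\ges1.
\end{equation}

\medskip\noindent\textbf{Step 3. Return times.}
Let $\mathcal I$ index the $L_1$-blocks $I_i=[iL_1,(i+1)L_1)$ that meet the image of $\pi_{L_*}$. Thus $|\mathcal I|\approx Z_1$. The images of $\pi_{L_*}$ and $\pi_{L_1}$ are covered by $\les1$ intervals of length $L_*$ and $L_1$ respectively. For each $i$ choose an interval of the first family meeting $I_i$, and one of the second containing $\pi_{L_1}(iL_1)$. These choices split $\mathcal I$ into $\les1$ groups.

Let $t_i$ be the amount by which $\pi_{L_1}$ translates $I_i$, minus the same amount for one chosen member of its group. Within a group, $t_i=\mathrm{const}-iL_1+O(L_1)$. Hence
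\begin{equation}\label{eq:ti}
t_i\ll L_*,\qquad\text{and any interval of length $L_1$ contains $t_i$ for $\les1$ indices $i$.}
\end{equation}

Define $i(y)$ by $\pi_{L_*}\pi_{L'}y\in I_{i(y)}$. Call $y$ and $y'$ \emph{equivalent} if the following all hold:
\begin{itemize}
\item $y$ and $y'$ lie in one $L'$-block, and $\pi_{L'}y$ and $\pi_{L'}y'$ lie in one $L_*$-block;
\item $i(y)$ and $i(y')$ lie in one group;
\item $\pi_{L_1}\pi_{L_*}\pi_{L'}y=\pi_{L_1}\pi_{L_*}\pi_{L'}y'$.
\end{itemize}
In that case $U_m(y)=U_m(y')$ and $y'=y+t_{i(y)}-t_{i(y')}$. An $L$-small set meets $\les(L/L_*)L_1=L/Z_1$ equivalence classes.

The set $\Omega_i=\pi_{L_*}^{-1}(I_i)$ meets each $L_*$-block in an interval of length at most $L_1$. Put
\[
\psi_i(y)=\max\big(0,1-\operatorname{dist}(y,\Omega_i)/L_1\big),\qquad\tilde\psi_i=\psi_i\circ\pi_{L'}.
\]
Then $\tilde\psi_{i(y)}(y)=1$. Since $L_1\ge M$, we also have $\E_{h\le H}\tilde\psi_i(v+mh)\ll1/Z_1$ for all $v$.

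For given $m$ and $h$, group the $v$ in \eqref{eq:CU} by the class of $v+mh$, and apply the Cauchy--Schwarz inequality over the classes. As all inner products are non-negative,
\[
\Big(\frac1L\sum_v\langle\bC_m(v)(h),U_m(v+mh)\rangle\Big)^2\les\frac1{LZ_1}\sum_v\sum_{i,j\in\mathcal I}\tilde\psi_i(v+mh)\langle\bC_m(v)(h),\bC_m(v+t_i-t_j)(h)\rangle.
\]
Introduce the weights
\[
Q_m=Q_m(\lambda,\lambda',v,i,j)=L|\mathcal I|^{-2}A_m(\lambda,v)A_m(\lambda',v+t_i-t_j)
\]
and the functions $\mathcal A_{\lambda\lambda'}(h)=\langle\bc_\lambda(h),\bc_{\lambda'}(h)\rangle\in[0,1]$. Averaging over $m$ and $h$, we obtain
\begin{equation}\label{eq:weighted}
\E_m\sum_{\lambda,\lambda',v,i,j}Q_m\cdot Z_1\E_{h\le H}\tilde\psi_i(v+mh)\mathcal A_{\lambda\lambda'}(h)\ges1.
\end{equation}
By \eqref{eq:A}, the total weight for given $(m,\lambda,i)$ is $\les\Pr(\lambda)/|\mathcal I|$. Symmetrically, the total weight for given $(m,\lambda')$ is $\les\Pr(\lambda')$.

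\medskip\noindent\textbf{Step 4. Removing $\tilde\psi_i$.}
The factor multiplying $Q_m$ in \eqref{eq:weighted} is $O(1)$, and it is also at most $Z_1\langle\bc_\lambda,\bc_{\lambda'}\rangle$. So the $\omega_0$-crowded $\lambda$ contribute $\les X^{-\eta(\omega_0)}$, and the pairs that are not $\omega_0$-neighbours contribute $\les X^{z-\eta(\omega_0)}$. We discard both.

Write $\psi_i=\psi_i^0+\phi_i$, where $\psi_i^0(y)=\E_{u\le L_*}\psi_i(y+u)\ll1/Z_1$. The function $\phi_i$ satisfies the hypotheses of Lemma \ref{lem:dilate}. Choose $v_m$ to attain the maximum below, and $a_m$ to be the corresponding phase. The lemma and the Cauchy--Schwarz inequality give
\[
\E_m\max_{v\in\mathcal V}\big|\E_{h\le H}\phi_i(\pi_{L'}(v+mh))\mathcal A_{\lambda\lambda'}(h)\big|\les Z^{-1/2}
\]
for each $i,\lambda,\lambda'$. Each remaining $\lambda$ is paired with at most $X^{2\omega_0}$ labels $\lambda'$. So $\phi_i$ contributes $\les X^{2\omega_0}Z_1Z^{-1/2}\les X^{-\zeta/5}$ to \eqref{eq:weighted}. The part $\psi_i^0$ must therefore contribute $\ges1$, that is,
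\begin{equation}\label{eq:unweighted}
\E_m\sum_{\lambda,\lambda',v,i,j}Q_m\,\langle\bc_\lambda,\bc_{\lambda'}\rangle\ges1.
\end{equation}

\medskip\noindent\textbf{Step 5. Conclusion.}
Let $\tau$ be the law of $t_i$, and $\tau_2$ the law of $t_i-t_j$, for independent uniform $i,j\in\mathcal I$. Write $A_{m,\lambda}=A_m(\lambda,\cdot)$. Then
\[
\sum_{v,i,j}Q_m=L\langle\tau*A_{m,\lambda},\tau*A_{m,\lambda'}\rangle_{\ell^2(\Z)}.
\]
Let $\omega>0$ be any fixed number. By \eqref{eq:crowded} we may restrict \eqref{eq:unweighted} to $\omega$-neighbours $\lambda,\lambda'$, neither of which is $\omega$-crowded. These pairs form a graph of degree at most $X^{2\omega}$. Using $2\langle a,b\rangle\le\|a\|^2+\|b\|^2$, we get
\[
\E_m\sum_\lambda L\|\tau*A_{m,\lambda}\|_2^2\ges X^{-2\omega}.
\]
Since $\omega$ is arbitrary, the left-hand side is $\ges1$.

Now $\|\tau*A\|_2^2=\langle A,\tau_2*A\rangle$, and $\E_m\sum_\lambda L\|A_{m,\lambda}\|_2^2\les1$ by \eqref{eq:A}. So the Cauchy--Schwarz inequality gives $\E_m\sum_\lambda L\|\tau_2*A_{m,\lambda}\|_2^2\ges1$. In other words,
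\[
\E_m\sum_{\lambda,v}A_m(\lambda,v)\,\E_{k\sim\tau_2*\tau_2}LA_m(\lambda,v+k)\ges1.
\]
Apply the last bound of \eqref{eq:A} to the second factor, and recall the definition of $A_m$ for the first. By positivity and locality,
\[
\E_x\E_m\E_{s\sim\sigma}\E_{k\sim\tau_2*\tau_2}\langle\bc_{\ell(x)},\bU_m(mx+s+k)\rangle\ges1.
\]
Hence $\mathcal E(\nu'*\nu')\ges1$ for $\nu'=\nu*\tau_2$.

By \eqref{eq:ti}, $\nu'$ is supported on an interval of length $O(L_*)$ around $0$. Let $|I|=L_0$. For each $j$, the interval $I-t_i+t_j$ meets the support of $\nu$ for $\les1$ indices $i$. Thus $\nu'(I)\les L_0/(L_1Z_1)$. So $t+z$ is admissible, a contradiction.
\end{proof}

\part{Equidistribution along primes}

\section{Major arcs and type I sums}\label{sec:typeI}

Fix a small $\eps>0$. Fix a smooth even function $V$ with $\one_{[-1,1]}\le V\le\one_{[-2,2]}$, and let $\widehat V$ be its Fourier transform. For an integer $R\ge2$ and $L\ge4R^2$ put
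\[
\kappa_L(t)=\frac1L\widehat V\Big(\frac tL\Big),\qquad K_L(t)=\kappa_L(t)\sum_{r\le R}c_r(t).
\]
The Fourier transform $\widehat K_L(\theta)$ is the sum of the bumps $V(L(\theta-c/r))$ over all reduced fractions with $r\le R$. These have disjoint supports, so $0\le\widehat K_L\le1$. Also $\|K_L\|_1\ll R^2$. The tails of $\kappa_L$ beyond $LX^\delta$, for fixed $\delta>0$, cause errors $O(X^{-100})$, which we ignore.

We quote two results. The first is a special case of the Ionescu--Wainger theorem for canonical fractions, due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}.

\begin{lemma}\label{lem:IW}
There is an absolute constant $C_0$ such that $\|g*K_L\|_{\ell^8(\Z)}\ll_\delta R^\delta\|g\|_{\ell^8(\Z)}$ for all $\delta>0$ and $L\ge R^{C_0}$.
\end{lemma}

The second is Vinogradov's lemma, see \cite[Lemmas 3.2 and 4.5]{GT1}.

\begin{lemma}\label{lem:vino}
There is an absolute constant $C$ with the following property. Let $g(m)=\lambda m^k+\cdots$ be a real polynomial, $k\in\{1,2\}$. Let $0<\delta<1/2$, $\gamma\le\delta/4$ and $M\ge\delta^{-C}$. If $\|g(m)\|\le\gamma$ for at least $\delta M$ integers $m\sim M$, then $\|r\lambda\|\ll\delta^{-C}\gamma M^{-k}$ for some $1\le r\ll\delta^{-C}$.
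\end{lemma}

From now on
\[
R=\lfloor X^{\eps/(10^4+C_0)}\rfloor,\qquad Y=\lfloor X^{1-\eps/2}\rfloor,\qquad f^\circ=f-f*K_Y.
\]

\begin{proposition}\label{prop:typeI}
There is $\eta=\eta(\eps,\Phi)>0$ such that, for large $X$ and all $M\le X^{1/2-\eps}$,
\[
\sum_{m\sim M}\Big|\sum_{n\in\Z}f^\circ(mn)\Big|\le X^{1-\eta}.
\]
\end{proposition}

\begin{proof}
Suppose the left-hand side is $\ges X$. If $L\ge8MR$, then $\widehat K_L(a/m)$ is $1$ when the reduced denominator of $a/m$ is at most $R$, and $0$ otherwise. So the inner sums vanish if $2M\le R$, and we may assume $2M>R$. For the same reason we may replace $f^\circ$ by $F=f-f*K_L$ with $L=8MR$.

Put $H=R^2$, $L_2=2MH\le N$ and $G_m(y)=|\E_{h\le H}F(y+mh)|$. This function is $10L_2$-local. By Lemma \ref{lem:collide} with $\sigma=\delta_0$ and the Cauchy--Schwarz inequality,
\[
1\les\big(\E_m\E_xG_m(\pi_{L_2}(mx))\big)^2\les\frac1{L_2}\E_m\sum_{v\in\pi_{L_2}(\Z)}G_m(v)^2.
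\]
On the right we may restrict $f$ to an $L_2$-small set. By Plancherel's theorem there is $\theta$ with
\[
|1-\widehat K_L(\theta)|^2\,\E_m|\E_{h\le H}e(mh\theta)|^2\ges1.
\]
Then $\|m\theta\|\les1/H$ for $\ges M$ values of $m$. By Lemma \ref{lem:vino}, $\|r\theta\|\les1/(MR^2)$ for some $r\les1$. But then $\widehat K_L(\theta)=1$, a contradiction.
\end{proof}

\section{An inverse theorem for type II sums}\label{sec:inverse}

In this section $X^\eps\le M\le X^{1/3-\eps}$.

\begin{proposition}\label{prop:inverse}
Let $F:\Z\to\C$ be $M$-local, vanish outside $[-X,2X]$, and satisfy
\begin{equation}\label{eq:L8}
\sum_{y\in I}|F(y)|^8\les M\quad\text{for every interval $I$ of length $M$.}
\end{equation}
Suppose that $|\sum_{m\sim M}\sum_na_mb_nF(mn)|\ges X$ with $|a_m|,|b_n|\le1$. Then there are integers $1\le d\les1$ and $s$, a primitive character $\chi$ of modulus $\les M$, and an interval $I$ of length at most $M$, such that
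\[
\Big|\sum_{y\in I}F(dy+s)\chi(y)\Big|\ges M.
\]
\end{proposition}

We keep these hypotheses for the rest of the section. By \eqref{eq:L8} and the divisor bound,
\begin{equation}\label{eq:L8m}
\frac1N\sum_n\E_m|F(mn+s)|^8\les1\qquad\text{uniformly for }|s|\le2X.
\end{equation}

\subsection{Applying Proposition \ref{prop:smooth}}

\begin{lemma}\label{lem:T}
There are an integer $1\le h\les1$, a function $\beta$ supported on $|n|\le10N$ with $|\beta|\le1$, and a probability measure $\nu$ on $[-X,X]$ with the following properties. First, $\nu(I)\les M/X$ whenever $|I|=M$. Second, with $G_m(y)=F(y+mh)\overline{F(y)}$, the quantity
\[
\mathcal T=\frac1N\sum_n\beta(n)\,\E_m\E_{s\sim\nu*\nu}G_m(mn+s)
\]
satisfies $|\mathcal T|\ges1$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and put $H_0=\lfloor X^\delta\rfloor$. Consider the vectors $u_m(y)=(F(y+mh))_{h\le H_0}$ and $\mathbf b(n)=(\overline{b_{n+h}})_{h\le H_0}$, with the normalised inner product. Averaging over the shifts $n\mapsto n+h$ gives
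\[
\E_x\E_m|\langle u_m(mx),\mathbf b(x)\rangle|\ges1.
\]
By \eqref{eq:L8m}, this stays true if we discard the terms with $\|u_m(mx)\|>B$, for a suitable $B=X^{o(1)}$. Put $U_m(y)=B^{-2}u_m(y)u_m(y)^*$ if $\|u_m(y)\|\le B$, and $U_m(y)=0$ otherwise. Since $\langle uu^*,vv^*\rangle=|\langle u,v\rangle|^2$, we obtain $\mathcal E(\delta_0)\ges1$.

Proposition \ref{prop:smooth} with $L_0=3MH_0$ gives $\nu$ with $\mathcal E(\nu*\nu)\ges1$ and $\nu(I)\les X^\delta M/X$ for $|I|=M$. By positivity, $\mathcal E$ can only increase if we restore the discarded terms. Therefore
\[
\E_{h,h'\le H_0}\frac1N\sum_n\big|\E_m\E_{s\sim\nu*\nu}F(m(n+h)+s)\overline{F(m(n+h')+s)}\big|^2\ges1.
\]
Each pair $(h,h')$ gives $\les1$ by \eqref{eq:L8m}, so the diagonal is negligible. Hence for some $1\le h\le H_0$ the function $b(n)=\E_m\E_sG_m(mn+s)$ satisfies $\sum|b|^2\ges N$. Also $\sum|b|^4\les N$ by \eqref{eq:L8m}, so $\sum|b|\ges N$. Take $\beta$ to be the conjugate sign of $b$, and let $\delta\to0$ by the diagonal argument.
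\end{proof}

\subsection{The large spectrum of $\nu$}

Put $Q_0=100\lceil X\rceil$, regard $F$ and $G_m$ as functions on $\Z/Q_0\Z$, and let $\theta$ run over $Q_0^{-1}\Z/\Z$. Write
\[
G_m(y)=\sum_\theta\widehat G_m(\theta)e(\theta y),\qquad\widehat\nu(\theta)=\E_{s\sim\nu}e(\theta s),\qquad\widehat\beta(\xi)=\frac1N\sum_n\beta(n)e(\xi n).
\]
Then
\begin{equation}\label{eq:Tfourier}
\mathcal T=\E_m\sum_\theta\widehat\nu(\theta)^2\,\widehat G_m(\theta)\,\widehat\beta(m\theta).
\end{equation}
Put $\gamma_r=r\,\Pr(r\mid s-s')$, where $s,s'$ are independent with law $\nu$. The divisor bound and $\Pr(s=s')\les M/X$ give
\begin{equation}\label{eq:gamma}
\sum_{r\le X^{1/2}}\gamma_r/r\les1.
\end{equation}
By Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_\theta|\widehat G_m(\theta)|^2\les1,\qquad\sum_\theta|\widehat\nu(\theta)\widehat\beta(m\theta)|^2\ll\gamma_m.
\end{equation}
Majorising by Fej\'er kernels, we get in the same way, for all real $\xi$ and $r\le X^{1/2}$,
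\begin{equation}\label{eq:fejer}
\sum_{\|\theta-\xi\|\le1/M}|\widehat\nu(\theta)|^2\les1,\qquad\sum_{\|r\theta-\xi\|\le r/X}|\widehat\nu(\theta)|^2\ll\gamma_r.
\end{equation}

For fixed $0<\delta<1/10$ let
\[
\mathcal Q_\delta=\{r\le MX^\delta:\ \gamma_r\ge rX^{-\delta}\}.
\]
By \eqref{eq:gamma}, $|\mathcal Q_\delta|\les X^\delta$. Let $\Theta_\delta$ be the set of $\theta$ within $X^{\delta-1}$ of a reduced fraction whose denominator lies in $\mathcal Q_\delta$.

\begin{lemma}\label{lem:spectrum}
For each fixed $\delta$ there is a fixed $\eta>0$ such that
\[
\E_m\sum_{\theta\notin\Theta_\delta}|\widehat\nu(\theta)|^2\,|\widehat G_m(\theta)|\,|\widehat\beta(m\theta)|\le X^{-\eta}.
\]
\end{lemma}

\begin{proof}
Suppose the left-hand side is $\ges1$. By \eqref{eq:gamma}, \eqref{eq:parseval} and the Cauchy--Schwarz inequality, the terms with $\gamma_m\ge X^c$ or $|\widehat\nu(\theta)|\le X^{-c}$ contribute $\les X^{-c/2}$. So we may assume that $\gamma_m\les1$ and $|\widehat\nu(\theta)|\ges1$. By \eqref{eq:fejer} this leaves $\les M$ values of $\theta$.

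By dyadic pigeonholing there is a set $\mathcal P$ of pairs $(m,\theta)$ on which $|\widehat G_m(\theta)|\approx g_0$ and $|\widehat\beta(m\theta)|\approx\beta_0$, with $|\mathcal P|g_0\beta_0\ges M$. By \eqref{eq:parseval}, $|\mathcal P|g_0^2\les M$ and $|\mathcal P|\beta_0^2\les M$. Hence, for some $\Delta\ges1$,
\[
g_0\approx\beta_0\approx\Delta^{-1/2},\qquad|\mathcal P|\approx M\Delta.
\]
By the large sieve, the points $m\theta$ lie within $1/N$ of a set $\Xi$ of size $\les\Delta$. Assign to each pair one $\xi\in\Xi$ with
\begin{equation}\label{eq:lift}
\|m\theta-\xi\|\le1/N.
\end{equation}
By \eqref{eq:fejer}, each $(m,\xi)$ arises from $\les1$ pairs, and we keep only one of them. We now have $\approx M\Delta$ triples $(m,\xi,\theta)$, in which $(m,\xi)$ determines $\theta$ and $(m,\theta)$ determines $\xi$.

Our first goal is the following statement.
\begin{quote}
$(*)$ There are $\xi\in\Xi$ and a set $\mathcal M$ of $\ges M$ integers $m$, with triples $(m,\xi,\theta_m)$, such that each $\theta_m$ satisfies $\|r\theta_m\|\les1/N$ for some $1\le r\les M$.
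\end{quote}

\medskip\noindent\textbf{Proof of $(*)$ when $\Delta\les1$.}
Some $\xi$ has a set $\mathcal M$ of $\ges M$ values of $m$, and $|\widehat G_m(\theta_m)|\ges1$ for these. We adapt an argument of Gowers \cite{Go}. With $F_u(y)=F(y+u)\overline{F(y)}$ we have
\[
|\widehat G_m(\theta)|^2=\E_{u\bmod Q_0}e(-\theta u)\sum_\alpha|\widehat F_u(\alpha)|^2e(\alpha mh),\qquad\sum_\alpha|\widehat F_u(\alpha)|^2\les1.
\]
Hence $\E_u\max_\alpha|\sum_{m\in\mathcal M}e(\alpha m-\theta_mu)|\ges M$. Van der Corput's inequality gives an integer $1\le i\les1$ with
\[
\E_u\Big|\sum_{m,\,m+i\in\mathcal M}e((\theta_{m+i}-\theta_m)u)\Big|^2\ges M^2.
\]
By orthogonality there is $\lambda$ with $\theta_{m+i}-\theta_m=\lambda$ for $\ges M$ values of $m$. For these, \eqref{eq:lift} gives $\|i\theta_m+(m+i)\lambda\|\le2/N$. Multiplying by $m$, we get
\[
\|i\xi+m(m+i)\lambda\|\ll M/N.
\]
By Lemma \ref{lem:vino}, $\|k\lambda\|\les1/X$ for some $1\le k\les1$. Therefore $\|ki\theta_m\|\les1/N$, which proves $(*)$.

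\medskip\noindent\textbf{Proof of $(*)$ when $\Delta\ge X^c$ for a fixed $c>0$.}
If half of the triples have $\|r\theta\|\le2/N$ for some $1\le r\le M$, we are done. Otherwise we discard those triples, and then $(\xi,\theta)$ determines $m$.

By the Cauchy--Schwarz inequality there are $\ges M\Delta^2$ pairs of triples $(m,\xi,\theta)$, $(m',\xi',\theta)$ with the same $\theta$. Only $\les M\Delta^{5/3}$ of them have $(m,m')\ge M\Delta^{-1/3}$, since then $m'/m$ has $O(\Delta^{2/3})$ possible values. So we can fix $\xi,\xi'$ and $G\ll M\Delta^{-1/3}$ such that there are $\ges M$ pairs with $g=(m,m')\sim G$. These pairs have distinct $m$. A line through the origin contains $O(G)$ of the points $(m,m')$, so they do not lie on one such line.

Take real representatives and write
\[
m\theta=\xi+a+O(1/N),\qquad m'\theta=\xi'+a'+O(1/N),\qquad a,a'\in\Z.
\]
The integer points $(m,m',a'm-am')$ lie in the symmetric convex body
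\[
|x|,|x'|\le2M,\qquad|x'\xi-x\xi'-y|\ll M/N.
\]
Its volume is $\ll M^3/N\le MX^{-3\eps}$. A symmetric convex body containing a basis of lattice vectors of the ambient space has $O(\text{volume})$ lattice points. So our $\ges M$ points lie in a plane $Ax+Bx'+Cy=0$, with coprime integers $A,B,C$. Since the $(m,m')$ are not on a line through the origin, we may take $C>0$.

The integer points of this plane project to a lattice of index $C$ in $\Z^2$. Put $\alpha=C\xi+B$, $\alpha'=C\xi'-A$ and $T=1+|\alpha|N/C$. On the plane, our points satisfy $|\alpha m'-\alpha'm|\ll CM/N$. This confines $(m,m')$ to a symmetric convex region of area $\ll M^2/T$. Since $g$ divides $a'm-am'$, the points $(m,m')/g$ also belong to the lattice. They take $\ges M/G$ values, not on a line through the origin, in the region scaled by $1/G$. Hence $M/G\les M^2/(TG^2C)$, that is,
\[
CGT\les M.
\]
The equation of the plane reads $m'(Ca-B)=m(A+Ca')$, so $g(Ca-B)/m$ is an integer. Finally,
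\[
gC\theta=\frac{g(Ca-B)}m+\frac{g\alpha}m+O\Big(\frac{gC}X\Big),
\]
whence $\|gC\theta\|\ll CGT/X\les1/N$. This proves $(*)$.

\medskip\noindent\textbf{Finding a common denominator.}
For $m\in\mathcal M$ write $\theta_m=a_m/r_m+\vartheta_m$, where $(a_m,r_m)=1$, $r_m\les M$ and $r_m|\vartheta_m|\les1/N$. By \eqref{eq:lift}, $\|\xi-ma_m/r_m\|\les M/(Nr_m)$. Since $M^2/N\le X^{-3\eps}$, all the fractions $ma_m/r_m$ agree modulo $1$. Let $c_0/q$ be their reduced form. With $d_m=(m,r_m)$ we have
\begin{equation}\label{eq:cong}
r_m=qd_m,\qquad(m/d_m)a_m\equiv c_0\pmod q,\qquad m\vartheta_m=\vartheta+O(1/N),
\end{equation}
where $\vartheta$ does not depend on $m$. We now redefine $T=1+N|\vartheta|$. Then $\vartheta_m\ll T/X$, and $|\vartheta_m|\gg T/X$ if $T$ exceeds an absolute constant. Shrinking $\mathcal M$, we may assume that $d_m\sim D$. Then $qDT\les M$.

We claim that $D\les1$. Suppose that $D\ge X^{c}$ for some fixed $c>0$. Choose $|\epsilon_m|=1$ so that $\Sigma(s)=\E_{m\in\mathcal M}\epsilon_me(\theta_ms)$ satisfies $\E_{s\sim\nu}\Sigma(s)\ges1$. As $\nu\les M/X$ pointwise, for every fixed $k$ we have
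\[
\frac XM\les\sum_{|s|\le X}|\Sigma(s)|^{2k}\ll X\,\Pr\Big(\Big\|\sum_{i\le k}(\theta_{m_i}-\theta_{m_{k+i}})\Big\|\le\frac1X\Big),
\]
with $m_1,\dots,m_{2k}$ independent and uniform in $\mathcal M$. The sums $\sum_{i\le k}a_{m_i}/r_{m_i}$ have the form $j/(qd)$ with $d\le(2D)^k$. So distinct ones differ by $\gg1/(qD^{2k})$. The last probability is therefore $\ll(1+qD^{2k}T/X)P_0$, where $P_0$ is the probability that
\[
\sum_{i\le k}\frac{a_{m_i}}{qd_{m_i}}\equiv\sum_{i\le k}\frac{a_{m_{k+i}}}{qd_{m_{k+i}}}\pmod1.
\]
Multiplying this congruence by $q$ shows that every prime dividing one $d_{m_i}$ divides another. So their product is squarefull, which leaves $\les D^k$ choices for the $d_{m_i}$. Given these, each of $m_2,\dots,m_{2k}$ has $\ll M/D$ choices. The congruence then determines $a_{m_1}$ modulo $q$. By \eqref{eq:cong}, $m_1$ has $\les M/(qD)$ choices. Thus $P_0\les1/(qD^k)$, and
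\[
\frac XM\les\frac X{qD^k}+D^kT.
\]
Take the least $k$ with $qD^k\ge MX^\eps$; it is bounded. Then $D^kT\le MX^\eps DT\les M^2X^\eps$, while $X/M\ge M^2X^{3\eps}$. This is a contradiction, and the claim follows.

So we may assume that $r_m=r$ for all $m\in\mathcal M$, with $r\approx q$. Fix a numerator $a$ modulo $r$. The $\theta_m$ with this numerator lie in an arc of length $\ll T/X\le1/M$, so by \eqref{eq:fejer} they take $\les1$ values. By \eqref{eq:cong}, each value confines $m$ to an interval of length $\ll M/T$ and to one residue class modulo $r$. So each numerator accounts for $\les M/(rT)$ elements of $\mathcal M$.

It follows that $T\les1$ and that $\ges r$ numerators occur. Hence there are $\ges r$ frequencies $\theta$ with $|\widehat\nu(\theta)|\ges1$ and $\|r\theta\|\les r/X$. By \eqref{eq:fejer}, $\gamma_r\ges r$. So $r\in\mathcal Q_\delta$ and $\theta_m\in\Theta_\delta$, a contradiction.
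\end{proof}

\subsection{Proof of Proposition \ref{prop:inverse}}

By Lemma \ref{lem:spectrum}, the expression \eqref{eq:Tfourier} stays $\ges1$ in size if we insert the factor
\[
\sum_{r\in\mathcal Q_\delta}\ \sideset{}{^*}\sum_{c\bmod r}V\big(X^{1-\delta}\|\theta-c/r\|\big).
\]
Indeed this factor lies in $[0,1]$ and equals $1$ on $\Theta_\delta$. By M\"obius inversion it is a signed sum of $\les X^\delta$ similar factors, in which $c$ runs over all residues modulo a single $q\le MX^\delta$. Such a factor corresponds to convolution with $q\one_{q\mid t}\kappa_{X^{1-\delta}}(t)$.

We choose the largest term, return to physical space, fix the value of $s$, and let $\delta\to0$ by the diagonal argument. This gives $q\les M$, $Y_1\approx X$ and $s\in\Z$ such that
\begin{equation}\label{eq:kernel}
\Big|\sum_{y,y'}k(y,y')F(y'+s)\overline{F(y+s)}\Big|\ges XM.
\end{equation}
Here $y'=y+mh$ with $m\sim M$, and
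\[
k(y,y')=Mq\sum_{n:\ mn\equiv y\ (q)}\beta(n)\kappa_{Y_1}(y-mn)\ll(y,y',q).
\]
It is essential here that $m$ runs over all integers $m\sim M$ with no coefficient.

Cut the $(y,y')$-plane into squares of side $M_1\le M$, with $M_1\approx M$. By H\"older's inequality and \eqref{eq:L8}, on an interval of length $M_1$ we have
\begin{equation}\label{eq:holder}
\sum_{d\mid y}|F(y+s)|\les(M_1/d+1)^{7/8}M^{1/8}.
\end{equation}
So the sum of $(y,y',q)|F(y+s)F(y'+s)|$ over one square is $\les M_1^{7/4}M^{1/4}$. A proportion $O(M_1/M)$ of the squares meet the boundary of the region $Mh<y'-y\le2Mh$, and we discard them. On the others we freeze $y$ and $m$ in the factor $\kappa_{Y_1}(y-mn)$, with relative error $O(M_1N/Y_1)$. The total error in \eqref{eq:kernel} is $\les XM(M_1/M)^{3/4}$. It is acceptable if $M_1/M=X^{-o(1)}$ is small enough.

Hence some square contributes $\ges M^2$. On it the kernel has the form
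\[
k(y,y')=\one_{h\mid y'-y}\sum_{n\bmod q}\beta'(n)\one_{hy\equiv n(y'-y)\ (hq)},\qquad\beta'\ll1.
\]
This is a function modulo $hq$, invariant under multiplying $y$ and $y'$ by the same unit, and it is $\ll(y,y',q)$.

The terms with $yy'=0$ are negligible. Otherwise write $y=d_1y_1$ and $y'=d_2y_2$, where $d_1,d_2\ge1$ are composed of primes dividing $hq$ and $(y_1y_2,hq)=1$. There are $\les1$ possible pairs $(d_1,d_2)$, so one of them contributes $\ges M^2$. By \eqref{eq:holder} it has $d_1,d_2\les1$. For this pair the kernel is a function of $y_2/y_1\in(\Z/hq\Z)^\times$, of size $\les1$. Expanding it in characters, we obtain
\[
\sum_{\chi\bmod hq}|\tilde k(\chi)|\,|S_1(\chi)|\,|S_2(\chi)|\ges M^2,\qquad\sum_\chi|\tilde k(\chi)|^2\les1,
\]
where $S_i(\chi)$ is the sum of $F(d_iy+s)\chi(y)$ over an interval of length at most $M$. By orthogonality, $\sum_\chi|S_1(\chi)|^2\les(hq+M)M\les M^2$. So $|S_2(\chi)|\ges M$ for some $\chi$.

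Finally let $\chi^*$ be the primitive character inducing $\chi$, and write $\chi(y)=\chi^*(y)\sum_{d\mid(y,hq)}\mu(d)$. One value of $d$ contributes $\ges M$, and $d\les1$ by \eqref{eq:holder}. This proves the proposition.\qed

\section{Type II sums}\label{sec:typeII}

\begin{proposition}\label{prop:typeII}
There is $\eta=\eta(\eps,\Phi)>0$ such that, for large $X$, all $X^\eps\le M\le X^{1/3-\eps}$ and all $|a_m|,|b_n|\le1$,
\[
\Big|\sum_{m\sim M}\sum_na_mb_nf^\circ(mn)\Big|\le X^{1-\eta}.
\]
\end{proposition}

\begin{proof}
Suppose the sum is $\ges X$. Put $L^-=\lceil M/R\rceil$ and write
\[
f^\circ=(f-f*K_{L^-})+f*(K_{L^-}-K_Y).
\]
We show that neither term can contribute $\ges X$.

\medskip\noindent\textbf{The first term.}
Put $F=f-f*K_{L^-}$, with the kernel truncated to $|t|\le M$. Then $F$ is $M$-local. Lemma \ref{lem:IW}, applied to restrictions of $f$ to intervals of length $3M$, gives \eqref{eq:L8}. If $F$ contributes $\ges X$, Proposition \ref{prop:inverse} provides $d$, $s$, and a primitive $\chi$ of modulus $q\les M$.

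Put $g(dy+s)=\chi(y)$, and $g=0$ off this progression. Then $g$ has period $Q=dq$, and $|\sum_{y\in J}F(y)g(y)|\ges M$ for an interval $J$ of length $\les M$. The sequences $y\mapsto f(dy+s')$, cut off to any interval, have complexity $\les n^{3/2}$. So Lemma \ref{lem:char} with $D=1$ gives
\begin{equation}\label{eq:fg}
\sum_{y\in J}f(y+t)g(y+t')\les Mq^{-1/200}\qquad\text{uniformly in }t,t'.
\end{equation}
If $q\ge M^{1/4}$, then $\sum_JFg\les R^2M^{1-1/800}$ because $\|K_{L^-}\|_1\ll R^2$. This is a contradiction.

So suppose $q<M^{1/4}$. Let $g^\flat$ be the part of the Fourier series of $g$ with denominators at most $R$. Since $1/(QR)>2/L^-$, we have $g*K_{L^-}=g^\flat$. By M\"obius inversion over the divisors of $Q$, $g^\flat$ is a combination of translates of $g$ with total weight $\les1$.

The functions $(g\one_J)*K_{L^-}$ and $g^\flat\one_J$ differ only within $M/R^{1/2}$ of the endpoints of $J$. Both have $\ell^2$ norm $\les M^{1/2}$. Therefore
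\[
\sum_JFg=\sum_Jf\cdot(g-g^\flat)+O\big(X^{o(1)}MR^{-1/4}\big).
\]
If $Q\le R$ then $g=g^\flat$. Otherwise $q\ges R$ and \eqref{eq:fg} applies. In both cases $\sum_JFg\les MR^{-1/200}$, again a contradiction.

\medskip\noindent\textbf{The second term.}
We telescope $\kappa_{L^-}-\kappa_Y$ into $O(\log X)$ differences $\kappa_{L_1}-\kappa_{L_2}$, with integers $L^-\le L_1\le L_2\le\min(2L_1,Y)$. The second term becomes a sum of $\les R^2$ functions $e(cy/r)\phi(y)$, where $r\le R$ and
\[
\phi(y)=\sum_tf(y-t)e(-c(y-t)/r)(\kappa_{L_1}-\kappa_{L_2})(t).
\]
Take $Z=R^7$ and define $L',L,H$ as in Lemma \ref{lem:dilate}. The kernel $\kappa_{L_1}-\kappa_{L_2}$ has sum zero, so $\phi$ satisfies the three bounds of that lemma.

By Lemma \ref{lem:fold}, $\phi(y)=\epsilon(y)\phi(\pi_{L'}y)$ with $\epsilon$ unimodular and constant on $L'$-blocks. Likewise, for $h\le H$, $\phi(m(x+h))$ equals $\phi(\pi_L(mx)+mh)$ times a unimodular factor depending only on $m$ and $x$.

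Write $n=x+h$, average over $h\le H$, and split $h$ into residue classes modulo $r$. On each class the factor $e(cm(x+h)/r)$ can be absorbed into $a_m$. For each $x$ we apply Lemma \ref{lem:dilate} with $v_m=\pi_L(mx)$. This gives
\[
\sum_{m\sim M}\sum_na_mb_ne(cmn/r)\phi(mn)\les XRZ^{-1/2}.
\]
So the second term contributes $\les XR^3Z^{-1/2}=XR^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Cutting off a sequence to an interval adds at most $2n+1$ words of length $n$. So, after enlarging $\Phi$ and using a dyadic decomposition, it suffices to prove the following. For $f$ as in Section \ref{sec:basic}, fixed $w$ and every small fixed $\eps>0$,
\begin{equation}\label{eq:goal}
\sum_pf(p)\log p=\frac W{\varphi(W)}\sum_{(y,W)=1}f(y)+O\big((w^{-1/200}+\eps+o(1))X\big).
\end{equation}
In this section limits are ordinary limits as $X\to\infty$, uniform in $f$. The constants in $O(\cdot)$ and $\ll$ do not depend on $\eps$ or $w$. The function $f^\circ$ is negligible outside $\mathcal J=[X/4,2X]$.

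\subsection{The sieve}

Let $u=X^{1/3-2\eps}$, and let $\varrho$ be the indicator of the integers with no prime factor below $u$. We claim that, for $|\alpha_k|\le1$ and some $\eta>0$,
\begin{equation}\label{eq:harman}
\sum_{k\le X^{1/2-2\eps}}\alpha_k\sum_{n\ge1}\varrho(n)f^\circ(kn)=O(X^{1-\eta}).
\end{equation}
This is Harman's argument \cite[Theorem 3.1]{Ha}, which we recall. Write $\varrho(n)=\sum_{d\mid n}\mu(d)$, where $d$ has all prime factors below $u$. The terms with $d\le X^\eps$ are covered by Proposition \ref{prop:typeI} and the divisor bound.

If $d>X^\eps$, write $d=md'$, where $m$ is the shortest product of the largest primes of $d$ that exceeds $X^\eps$. Then $X^\eps<m\le X^{1/3-\eps}$. The only condition linking $m$ to the other variables is that the largest prime $p'$ of $d'$ is smaller than the least prime $p$ of $m$ (with $p'=1$ if $d'=1$). We separate the variables, at a cost $O(\log X)$, by
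\[
\one_{p'<p}=\int_0^1e(\alpha(p-p'))\sum_{1\le j\le u}e(-\alpha j)\,d\alpha.
\]
Proposition \ref{prop:typeII} and the divisor bound now give \eqref{eq:harman}.

For $y\in\mathcal J$ we have
\[
\varrho(y)-\sum_{\substack{p\mid y\\X^{1/3+5\eps}<p\le X^{1/2-2\eps}}}\varrho(y/p)=\one_{y\text{ prime}}+\one_{y\in\mathcal S}.
\]
Here $\mathcal S\subset\mathcal J$ consists of the products of three primes $\ge u$, and of the products $p_1p_2$ with $u\le p_1\le p_2$ and $p_1\notin(X^{1/3+5\eps},X^{1/2-2\eps}]$.

Write an element of $\mathcal S$ as $kp$, with $p$ its largest prime factor. Then $k\le(2X)^{2/3}$, and for given $k$ the prime $p$ runs over an interval. By Mertens' theorem, $\sum1/k\ll\eps$ over the $k$ that occur.

Let $\Psi_0$ be $\log X$ times the indicator of the primes in $\mathcal J$, and let $\Psi_1=\log X\cdot\one_{\mathcal S}$. Then $\sum\Psi_1\ll\eps X$. By \eqref{eq:harman} we have $\sum(\Psi_0+\Psi_1)f^\circ=o(X)$, so
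\begin{equation}\label{eq:major}
\sum_pf(p)\log p=\sum_y(\Psi_0+\Psi_1)(y)\,(f*K_Y)(y)+O(\eps X)+o(X).
\end{equation}

\subsection{The major arcs}

If $y'$ has no prime factor $\le R$, then
\begin{equation}\label{eq:ramanujan}
\sum_{r\le R}c_r(y-y')=\sum_{q\le R}\ \sideset{}{^*}\sum_{\chi\bmod q}\chi(y')\Lambda_\chi(y),\quad\Lambda_\chi(y)=\frac{q\overline\chi(y)}{\varphi(q)}\sum_{\substack{d\le R/q\\(d,q)=1}}\frac{\mu(d)}{\varphi(d)}c_d(y).
\end{equation}
(Functions of this type also appear in \cite{Gr}.) To see this, expand $e(-cy'/r)$ in characters modulo $r$. If $r=qd$, the character induced by a primitive $\chi$ modulo $q$ has coefficient $\chi(-cy')\mu(d)\overline\chi(d)\tau(\overline\chi)/\varphi(r)$, where $\tau$ is the Gauss sum. This vanishes unless $(d,q)=1$. In that case $\sum^*_{c\bmod r}\chi(c)e(cy/r)=\chi(d)\overline\chi(y)\tau(\chi)c_d(y)$, and $\chi(-1)\tau(\chi)\tau(\overline\chi)=q$.

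By \eqref{eq:ramanujan}, for $i=0,1$,
\begin{equation}\label{eq:expand}
\sum_y\Psi_i(y)(f*K_Y)(y)=\sum_{q\le R}\ \sideset{}{^*}\sum_{\chi\bmod q}\ \sum_yf(y)\Lambda_\chi(y)\Psi_{i,\chi}(y),\qquad\Psi_{i,\chi}=(\Psi_i\chi)*\kappa_Y.
\end{equation}
The function $\Psi_{i,\chi}$ is Lipschitz with constant $O(\log X/Y)$. We may therefore treat it as constant on intervals of length about $Y/R^{10}$, with total error $o(X)$ in \eqref{eq:expand}. On each such interval we apply Lemma \ref{lem:char} to the dyadic ranges of $d$. Up to that error, the contribution of $\chi$ is
\begin{equation}\label{eq:onechi}
\ll q^{-1/300}\sum_{X/2<y\le X}|\Psi_{i,\chi}(y)|.
\end{equation}

We now use a crude form of Gallagher's theorem \cite[Theorem 7]{Ga}, as stated in \cite[Lemma 4.3]{MV}. There is $c>0$ such that, for $\exp(\sqrt{\log x})\le P\le x^c$,
\[
\sum_{q\le P}\ \sideset{}{^*}\sum_{\chi\bmod q}\ \max_{\substack{J\subset[1,x]\\|J|\le x/P}}\Big|\sum_{p\in J}\chi(p)\log p\Big|\ll\frac xP,
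\]
where $J$ runs over intervals. Take $P=X/Y\ge R$ and $x=2X/k\ge X^{1/3}$, and sum by parts. With $k=1$ for $\Psi_0$, and summing over $k$ for $\Psi_1$, we find that uniformly in $y$,
\[
\sum_{q\le R}\ \sideset{}{^*}\sum_\chi|\Psi_{0,\chi}(y)|\ll1,\qquad\sum_{q\le R}\ \sideset{}{^*}\sum_\chi|\Psi_{1,\chi}(y)|\ll\sum_k\frac1k\ll\eps.
\]
By \eqref{eq:onechi}, $\Psi_1$ contributes $O(\eps X)+o(X)$ to \eqref{eq:major}. The characters with $q>\eps^{-300}$ contribute the same amount for $\Psi_0$.

For each of the finitely many remaining characters, the prime number theorem in short intervals and progressions (see for instance \cite{PPS}) gives $\Psi_{0,\chi}(y)=\one_{q=1}+o(1)$ on $(X/2,X]$. Using Lemma \ref{lem:char} once more to absorb the $o(1)$, we arrive at
\[
\sum_pf(p)\log p=\sum_yf(y)\sum_{d\le R}\frac{\mu(d)}{\varphi(d)}c_d(y)+O(\eps X)+o(X).
\]
Finally,
\[
\frac W{\varphi(W)}\one_{(y,W)=1}=\sum_{d\mid W}\frac{\mu(d)}{\varphi(d)}c_d(y).
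\]
The squarefree $d\le R$ that do not divide $W$ all exceed $w$. By Lemma \ref{lem:char} with $q=1$ they contribute $O(Xw^{-1/200})$. This proves \eqref{eq:goal} and Theorem \ref{thm:main}.\qed

\subsection{Proof of the corollaries}

In Corollaries \ref{cor:subshift} and \ref{cor:subst} it suffices to treat locally constant $F$ with $|F|\le1$. The sequences $f(n)=F(T^nx)$ then lie in one class $\mathcal F_\Phi$.

If $T$ is totally uniquely ergodic, the average of $f$ over each residue class modulo $W$ tends to the integral of $F$, uniformly in $x$. Letting $w\to\infty$ in Theorem \ref{thm:main} gives Corollary \ref{cor:subshift}.

The subshift of a primitive substitution is uniquely ergodic and has linear complexity \cite{Qu}, and all its eigenfunctions are continuous \cite{Ho}. By Robinson's form of the Wiener--Wintner theorem \cite{Ro}, the averages of $F(T^nx)e(an/W)$ converge for every $x$ and $a$. So the second average in Theorem \ref{thm:main} converges for every $w$. The upper and lower limits of the real and imaginary parts of \eqref{eq:avg} therefore differ by $O(w^{-1/200})$ for every $w$. This gives Corollary \ref{cor:subst}.

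Now let $T$ be an interval exchange and $F$ the indicator of an interval. The word $(F(T^jx))_{j\le n}$ is a step function of $x$ with $O(n)$ steps, so $f(n)=F(T^nx)$ has linear complexity. Each $T^W$ is a uniquely ergodic interval exchange, so all its orbits are equidistributed. Corollary \ref{cor:iet} follows in the same way as Corollary \ref{cor:subshift}.\qed

\begin{thebibliography}{99}

\bibitem{Bo1} J.~Bourgain. An approach to pointwise ergodic theorems. In \emph{Geometric aspects of functional analysis (1986/87)}, Lecture Notes in Math. 1317, 204--223. Springer, 1988.

\bibitem{Bo2} J.~Bourgain. On the correlation of the M\"obius function with rank-one systems. \emph{J. Anal. Math.}, 120:105--130, 2013.

\bibitem{BG} J.~Bourgain and A.~Gamburd. Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb F_p)$. \emph{Ann. of Math. (2)}, 167:625--642, 2008.

\bibitem{Bu} D.~A. Burgess. On character sums and $L$-series, I and II. \emph{Proc. London Math. Soc. (3)}, 12:193--206, 1962, and 13:524--536, 1963.

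\bibitem{CV} S.~Chang and J.~Verwee. Terminal blocks of primes in Pisot numeration systems. arXiv:2610.10026, 2026.

\bibitem{DMS} M.~Drmota, C.~M\"ullner, and L.~Spiegelhofer. Primes as sums of Fibonacci numbers. arXiv:2109.04068, 2021.

\bibitem{DFI} W.~Duke, J.~B. Friedlander, and H.~Iwaniec. Equidistribution of roots of a quadratic congruence to prime moduli. \emph{Ann. of Math. (2)}, 141:423--441, 1995.

\bibitem{Fe} S.~Ferenczi. Rank and symbolic complexity. \emph{Ergodic Theory Dynam. Systems}, 16:663--682, 1996.

\bibitem{FM} S.~Ferenczi and C.~Mauduit. On Sarnak's conjecture and Veech's question for interval exchanges. \emph{J. Anal. Math.}, 134:545--573, 2018.

\bibitem{FKL} K.~Fr\k{a}czek, A.~Kanigowski, and M.~Lema\'nczyk. Prime number theorem for regular Toeplitz subshifts. arXiv:2004.10418, 2020.

\bibitem{FH} N.~Frantzikinakis and B.~Host. The logarithmic Sarnak conjecture for ergodic weights. \emph{Ann. of Math. (2)}, 187:869--931, 2018.

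\bibitem{Ga} P.~X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.}, 11:329--339, 1970.

\bibitem{Go} W.~T. Gowers. A new proof of Szemer\'edi's theorem for arithmetic progressions of length four. \emph{Geom. Funct. Anal.}, 8:529--551, 1998.

\bibitem{Gr} B.~Green. On S\'ark\"ozy's theorem for shifted primes. \emph{J. Amer. Math. Soc.}, 37:1121--1201, 2024.

\bibitem{GT1} B.~Green and T.~Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math. (2)}, 175:465--540, 2012.

\bibitem{GT2} B.~Green and T.~Tao. The M\"obius function is strongly orthogonal to nilsequences. \emph{Ann. of Math. (2)}, 175:541--566, 2012.

\bibitem{Ha} G.~Harman. \emph{Prime-detecting sieves}. Princeton University Press, 2007.

\bibitem{HB} D.~R. Heath-Brown. The number of primes in a short interval. \emph{J. Reine Angew. Math.}, 389:22--63, 1988.

\bibitem{Ho} B.~Host. Valeurs propres des syst\`emes dynamiques d\'efinis par des substitutions de longueur variable. \emph{Ergodic Theory Dynam. Systems}, 6:529--540, 1986.

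\bibitem{KLR} A.~Kanigowski, M.~Lema\'nczyk, and M.~Radziwi\l\l. Prime number theorem for analytic skew products. arXiv:2004.01125, 2020.

\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan, and J.~Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478, 2024.

\bibitem{MR1} C.~Mauduit and J.~Rivat. Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers. \emph{Ann. of Math. (2)}, 171:1591--1646, 2010.

\bibitem{MR2} C.~Mauduit and J.~Rivat. Prime numbers along Rudin--Shapiro sequences. \emph{J. Eur. Math. Soc.}, 17:2595--2642, 2015.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan. The exceptional set in Goldbach's problem. \emph{Acta Arith.}, 27:353--370, 1975.

\bibitem{Mu} C.~M\"ullner. Automatic sequences fulfill the Sarnak conjecture. \emph{Duke Math. J.}, 166:3219--3290, 2017.

\bibitem{PPS} A.~Perelli, J.~Pintz, and S.~Salerno. Bombieri's theorem in short intervals. II. \emph{Invent. Math.}, 79:1--9, 1985.

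\bibitem{Qu} M.~Queff\'elec. \emph{Substitution dynamical systems: spectral analysis}. Lecture Notes in Math. 1294. Springer, second edition, 2010.

\bibitem{Ro} E.~A. Robinson, Jr. On uniform convergence in the Wiener--Wintner theorem. \emph{J. London Math. Soc. (2)}, 49:493--501, 1994.

\bibitem{Ta} T.~Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. \emph{Forum Math. Pi}, 4:e8, 2016.

\bibitem{Wi} M.~Wierdl. Pointwise ergodic theorem along the prime numbers. \emph{Israel J. Math.}, 64:315--336, 1988.

\end{thebibliography}
\end{document}
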